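\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\im}{\operatorname{Im}}

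\title[Localization with infinitely many frequencies]{Nonperturbative Localization
for Analytic Almost Periodic Schr\"odinger Operators with Infinitely Many Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Bourgain--Goldstein localization theorem to almost periodic
Schr\"odinger operators with infinitely many independent frequencies. Let
\(v\) be a real function on the infinite torus \(\T^{\N}\) with
\[
\sum_k|\widehat v(k)|\exp\Bigl(2\pi\sigma\sum_{j\geq1}j^\eta|k_j|\Bigr)<\infty
\]
for some \(\sigma>0\) and \(\eta>1\). For every phase \(\theta\) and almost
every frequency vector \(\alpha\), the operator with potential
\(v(\theta+x\alpha)\) has pure point spectrum wherever its Lyapunov exponent
is positive, and the eigenfunctions decay at the Lyapunov rate. No condition
is imposed on the size or the shape of \(v\). For every \(\eta>0\) and
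Diophantine \(\alpha\), we also prove that the Lyapunov exponent is continuous,
and that it is at least \((1-o(1))\log\lambda\) at all energies for the
potential \(\lambda v\), when \(v\) is nonconstant and \(\lambda\to\infty\).
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec1}

Let \(\T=\R/\Z\) and \(\N=\{1,2,\ldots\}\), and equip the infinite torus
\(\Omega=\T^{\N}\) with the product topology and its Haar probability measure
\(|\cdot|\). A frequency vector \(\alpha\in\Omega\), a phase
\(\theta\in\Omega\), and a continuous function \(v\colon\Omega\to\R\)
determine the almost periodic Schr\"odinger operator
\[
(H_{\alpha,v,\theta}\psi)(x)=\psi(x+1)+\psi(x-1)+v(\theta+x\alpha)\psi(x)
\]
on \(\ell^2(\Z)\). It is quasiperiodic when \(v\) depends on finitely many
coordinates.

For a continuous map \(A\colon\Omega\to\SL\), put
\[
A^{(n)}(\alpha,\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),
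\qquad
u_n(\theta)=\frac1n\log\|A^{(n)}(\alpha,\theta)\|,
\]
and define the Lyapunov exponent by
\begin{equation}\label{eqLE}
L(\alpha,A)=\lim_{n\to\infty}L_n=\inf_{n\geq1}L_n,
\qquad L_n=\int_\Omega u_n(\theta)\,d\theta .
\end{equation}
The equation \(H_{\alpha,v,\theta}\psi=E\psi\) corresponds to
\[
A_{v,E}(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},
\]
and we write \(L_v(\alpha,E)=L(\alpha,A_{v,E})\).

For analytic potentials on a finite-dimensional torus, the nonperturbative
theory rests on three facts. The Lyapunov exponent is continuous, it is
positive at large coupling, and its positivity implies Anderson localization
for almost every frequency. We ask whether these facts persist when the number
of frequencies is infinite. We work with the analytic class and the
Diophantine condition used in infinite-dimensional KAM theory
\cite{BourgainNLS,MontaltoProcesi}.

\begin{definition}\label{def1}
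Let \(\Z^\infty_*\) be the set of finitely supported integer sequences. For
\(\sigma,\eta>0\), let \(\cA_{\sigma,\eta}\) be the space of scalar- or
matrix-valued Fourier series
\(F(\theta)=\sum_{k\in\Z^\infty_*}\widehat F(k)e^{2\pi ik\cdot\theta}\) with
\[
\|F\|_{\sigma,\eta}:=\sum_k\|\widehat F(k)\|e^{2\pi\sigma|k|_\eta}<\infty,
\qquad |k|_\eta:=\sum_{j\geq1}j^\eta|k_j| .
\]
For \(\gamma>0\), let \(\DC(\gamma)\) be the set of \(\alpha\in\Omega\) such
that
\begin{equation}\label{eqDC}
\|k\cdot\alpha\|_{\T}\geq\gamma\prod_{j\geq1}(1+j^2k_j^2)^{-1},
\qquad k\in\Z^\infty_*\setminus\{0\}.
\end{equation}
\end{definition}

The series of \(F\in\cA_{\sigma,\eta}\) converges uniformly on
\[
\Omega_\sigma=\{\theta\in(\C/\Z)^{\N}:|\im\theta_j|\leq\sigma j^\eta
\text{ for all }j\}.
\]
Thus \(F\) is bounded there by \(\|F\|_{\sigma,\eta}\) and is holomorphic
along holomorphic curves in \(\Omega_\sigma\). The right side of \eqref{eqDC}
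is summable over \(k\), so \(|\Omega\setminus\DC(\gamma)|\leq C\gamma\).

Our main theorem is the following.

\begin{theorem}\label{thm1}
Let \(\sigma>0\) and \(\eta>1\), let \(v\in\cA_{\sigma,\eta}\) be real, and
let \(\theta\in\Omega\). For almost every \(\alpha\in\Omega\) the following
holds. If \(E\in\R\), \(L_v(\alpha,E)>0\), and \(\psi\neq0\) is a polynomially
bounded solution of \(H_{\alpha,v,\theta}\psi=E\psi\), then
\begin{equation}\label{eqdecay}
\lim_{|x|\to\infty}\frac{\log\bigl(|\psi(x)|^2+|\psi(x+1)|^2\bigr)}{2|x|}
=-L_v(\alpha,E).
\end{equation}
In particular, \(H_{\alpha,v,\theta}\) has pure point spectrum, with
exponentially decaying eigenfunctions, on \(\{E:L_v(\alpha,E)>0\}\). The same
conclusions hold for almost every pair \((\alpha,\theta)\).
\end{theorem}

Continuity and positivity hold on the whole scale of spaces.

\begin{theorem}\label{thm2}
Let \(\sigma,\eta,\gamma>0\).
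\begin{enumerate}
\item The function \(L(\alpha,A)\) is jointly continuous in
\(\alpha\in\DC(\gamma)\) and in the \(\SL\)-valued map
\(A\in\cA_{\sigma,\eta}\). In particular, \(E\mapsto L_v(\alpha,E)\) is
continuous for real \(v\in\cA_{\sigma,\eta}\) and \(\alpha\in\DC(\gamma)\).
\item If \(v\in\cA_{\sigma,\eta}\) is real and nonconstant and
\(0<\varepsilon<1\), there is \(\lambda_0=\lambda_0(v,\gamma,\varepsilon)>1\)
such that
\[
L_{\lambda v}(\alpha,E)\geq(1-\varepsilon)\log\lambda,
\qquad \lambda\geq\lambda_0,\quad\alpha\in\DC(\gamma),\quad E\in\R .
\]
\end{enumerate}
\end{theorem}

Together, the two theorems give localization on the entire spectrum.

\begin{corollary}\label{coro1}
Let \(\eta>1\), let \(v\in\cA_{\sigma,\eta}\) be real and nonconstant, and let
\(\lambda\geq\lambda_0(v,\gamma,1/2)\). For almost every
\((\alpha,\theta)\in\DC(\gamma)\times\Omega\), the operator
\(H_{\alpha,\lambda v,\theta}\) has an orthonormal basis of exponentially
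decaying eigenfunctions.
\end{corollary}

An explicit example is the potential
\[
\sum_{j\geq1}c_j\cos2\pi(\theta_j+x\alpha_j),
\qquad |c_1|>2,\qquad |c_j|\leq Ce^{-cj^\eta},\quad\eta>1,
\]
with arbitrary \(C,c>0\). Herman's subharmonicity argument \cite{Herman},
applied in \(\theta_1\) with the other coordinates fixed, gives
\(L\geq\log(|c_1|/2)>0\) at all energies. By Theorem~\ref{thm1}, this operator
is localized for almost every \((\alpha,\theta)\). The remaining coefficients
need not be small.

\subsection*{Context and related results}

Jitomirskaya \cite{Jitomirskaya} proved localization for the supercritical
almost Mathieu operator at Diophantine frequencies and almost every phase.
Bourgain--Goldstein \cite{BourgainGoldstein} showed that, for general analytic
potentials with one or two frequencies, positive Lyapunov exponents imply
localization at a fixed phase for almost every frequency. We refer to
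\cite{BourgainBook,JLS} for more frequencies and for higher-dimensional
lattices. For one frequency, Ge--Jitomirskaya \cite{GeJitomirskaya} recently
obtained localization at every Diophantine frequency.

Positivity at large coupling is due to Herman \cite{Herman} and
Sorets--Spencer \cite{SoretsSpencer} for one frequency, and to
\cite{BourgainGoldstein,GoldsteinSchlag} for several Diophantine frequencies.
Continuity was proved by Goldstein--Schlag \cite{GoldsteinSchlag} and
Bourgain--Jitomirskaya \cite{BourgainJitomirskaya}. Bourgain \cite{BourgainTd}
removed the Diophantine condition from both results on \(\T^d\); see also
\cite{DuarteKlein}. Continuity can fail for smooth quasiperiodic cocycles
\cite{WangYou} and for limit-periodic potentials \cite{DGK}.

The positive results above concern a fixed finite number \(d\) of frequencies.
Their large deviation estimates and frequency elimination lemmas use induction
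on \(d\), and the exponents deteriorate with \(d\). This prevents a direct
passage to the limit. Indeed, a transfer matrix of length \(n\) can be
sensitive to perturbations of size \(e^{-cn}\), and hence to about
\(n^{1/\eta}\) coordinates of \(\theta\).

With infinitely many frequencies, the spaces \(\cA_{\sigma,\eta}\) have been
studied perturbatively, for instance in the reducibility theorem of
Montalto--Procesi \cite{MontaltoProcesi}. Localization is also known for
specially constructed almost periodic potentials
\cite{Craig,Poschel,DamanikGorodetski}. We know of no earlier version of
Theorem~\ref{thm1} or Theorem~\ref{thm2} for general potentials in any of the
spaces \(\cA_{\sigma,\eta}\). Our results cover the following ranges:
\[
\begin{array}{c|c|c}
&\text{continuity and positivity}&\text{localization}\\[1mm]\hline
\eta>1&\text{Theorem~\ref{thm2}}&\text{Theorem~\ref{thm1}}\\[1mm]
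0<\eta\leq1&\text{Theorem~\ref{thm2}}&\text{not settled here.}
\end{array}
\]
The restriction \(\eta>1\) is needed because our exceptional sets at scale
\(n\) have measure \(\exp(-c(\log n)^\beta)\) with \(\beta<\eta\), and the
proof of localization takes a union of polynomially many of them.

\subsection*{Strategy of the proof}

We keep the outline of \cite{BourgainGoldstein}. A generalized eigenvalue is
first approximated by an eigenvalue of a box at the origin, and frequencies
are then removed so that distant boxes are hyperbolic at all such
eigenvalues. Each step needs an argument that tolerates a growing number of
variables.

\smallskip
\noindent\textbf{1. Random lines through a maximum point.}
The function \(u_n\) is almost invariant under the rotation, so it is nearly
maximal along a piece of the orbit of its maximum point. In
Section~\ref{sec3} we draw a random line from a random point of this piece.
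Its direction is short in the first few coordinates, where the orbit is dense.
It is long in the others, where the strips of analyticity are wide. A point on
this line is almost uniformly distributed in \(\Omega\), so a one-variable
estimate yields a large deviation theorem. Reduction to lines is a classical
device for Remez-type inequalities \cite{BrudnyiGanzburg,NSV}. The avalanche
principle, iterated as in \cite{GoldsteinSchlag,BourgainJitomirskaya}, then
gives Theorem~\ref{thm2} in Section~\ref{sec4}.

\smallskip
\noindent\textbf{2. Eigenvalue counting.}
In Section~\ref{sec5} we show that, for most \(\alpha\), the eigenvalue
distribution of a large box is polynomially close to the density of states.
The Thouless formula converts this into a lower bound for the determinant at
all energies that are not extremely close to the spectrum of the box. This
replaces the semialgebraic counting of bad boxes along an orbit.

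\smallskip
\noindent\textbf{3. Random lines in frequency space.}
For most \(\alpha\), the eigenvalues \(E_k(\alpha)\) of the box at the origin
are holomorphic on a polydisc of polynomial radius. For large \(m\), a random
line of length about \(1/m\) in this polydisc moves the phase
\(\theta+m\alpha\) as in the first step, but hardly changes the frequency or
the energy. In Section~\ref{sec6} this gives a large deviation estimate at the
phase \(\theta+m\alpha\) and the energy \(E_k(\alpha)\), which replaces the
semialgebraic elimination lemma. Theorem~\ref{thm1} follows in
Section~\ref{sec7}.

\section{Two estimates from potential theory}
\label{sec2}

\begin{remark}[Convention on constants]
In Sections~\ref{sec2}--\ref{sec4}, the constants \(C,c>0\) are absolute
unless a dependence is indicated. In Sections~\ref{sec5}--\ref{sec7} they may
also depend on \(v,\sigma,\eta,\gamma\), but not on the scales. We write
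\(\cD(\alpha,\rho)\) for the open complex polydisc of radius \(\rho\) about
\(\alpha\in\T^d\).
\end{remark}

\subsection{Sublevel sets on a line}

The first lemma is a form of Cartan's estimate.

\begin{lemma}\label{lem1}
Let \(R\geq16\), \(M>0\), and \(a,\kappa\geq0\). Let \(\varphi\) be subharmonic
on \(\{|s|<R\}\), and suppose that
\[
\varphi\leq M,\qquad \varphi\leq a\ \text{ on }(-R,R),\qquad
\varphi(0)\geq a-\kappa .
\]
Then, for every \(b>0\),
\[
\bigl|\{t\in[0,1]:\varphi(t)<a-b\}\bigr|
\leq C\exp\Bigl(-\frac{cb}{\kappa+M/R}\Bigr).
\]
\end{lemma}

\begin{proof}
The two-constants theorem in the upper and lower half-discs gives
\(\varphi\leq a+CM/R\) on \(\{|s|<8\}\). Hence \(w=a+CM/R-\varphi\) is
nonnegative and superharmonic there, and \(w(0)\leq m:=\kappa+CM/R\). Write
\(w\) as the Green potential of a measure \(\mu\) plus a nonnegative harmonic
function. Evaluation at \(0\) shows that \(\mu(\{|\zeta|\leq2\})\leq m\).
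Harnack's inequality controls the harmonic part and the potential of the rest
of \(\mu\). Thus
\[
w(t)\leq Cm+\int_{|\zeta|\leq2}\log\frac9{|t-\zeta|}\,d\mu(\zeta),
\qquad 0\leq t\leq1 .
\]
Jensen's inequality gives \(\int_0^1e^{w(t)/(2m)}\,dt\leq C\), and
Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Zero-free polydiscs}

In the second lemma, it is important that the loss in the dimension is only
linear.

\begin{lemma}\label{lem2}
Let \(F\) be holomorphic on \(\{\alpha\in(\C/\Z)^d:|\im\alpha_j|<r\}\). Suppose
that \(|F|\leq e^{Q}\) on this domain and \(|F|\geq e^{-Q}\) on \(\T^d\). If
\(0<\kappa<r/16\), then
\[
\bigl|\{\alpha\in\T^d:F\text{ has a zero in }\cD(\alpha,\kappa/4)\}\bigr|
\leq6Qd\sqrt{\kappa/r}.
\]
\end{lemma}

\begin{proof}
For \(0\leq j\leq d\), set
\[
w_j(\alpha)=Q-\max_{|z_1|,\ldots,|z_j|\leq\kappa}
\log|F(\alpha+(z_1,\ldots,z_j,0,\ldots,0))| .
\]
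On \(\T^d\) we have \(0\leq w_d\leq\cdots\leq w_0\leq2Q\).

Fix real values of all coordinates except the \(j\)-th, and regard \(w_{j-1}\)
as a function \(w\) of that coordinate. It is periodic, nonnegative, and
superharmonic in the strip of half-width \(r\). Its horizontal mean
\(\overline w(y)\) is therefore concave and nonnegative, so
\(\overline w(y)\geq(1-|y|/r)\overline w(0)\). Put \(h=\sqrt{\kappa r}\).
Comparison with the Poisson integral on a circle of radius \(h\) gives
\[
\min_{|z|\leq\kappa}w(x+z)\geq\Bigl(1-\frac{2\kappa}h\Bigr)
\int_0^1w(x+he^{2\pi i\phi})\,d\phi .
\]
Integrating in \(x\) and in the other coordinates, we obtain
\(\int w_j\geq(1-3\sqrt{\kappa/r})\int w_{j-1}\). Summation over \(j\) yields
\(\int(w_0-w_d)\leq6Qd\sqrt{\kappa/r}\).

Outside a set of at most this measure, \(w_0(\alpha)-w_d(\alpha)\leq1\). For
such \(\alpha\), we have \(|F|\leq e|F(\alpha)|\) on \(\cD(\alpha,\kappa)\).
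By the Schwarz lemma,
\[
|F(\alpha+z)-F(\alpha)|\leq(1+e)\kappa^{-1}\|z\|_\infty|F(\alpha)|<|F(\alpha)|
\]
whenever \(\|z\|_\infty<\kappa/4\).
\end{proof}

\section{Random lines and large deviations}
\label{sec3}

Fix \(\sigma,\eta,\gamma>0\) and an exponent \(0<\beta<\eta\). In this section,
``\(n\) large'' means larger than a number depending only on these four
parameters.

\subsection{The random line at scale \(n\)}

Choose \(b\) with \(\beta/\eta<b<1\), and set
\[
R_n=(\log n)^\beta,\qquad D=\lfloor(\log n)^b\rfloor,\qquad
q_j=\lceil4+4\log j\rceil,\qquad
r_j=\begin{cases}D^{-\eta},&j\leq D,\\1,&j>D.\end{cases}
\]
Let \(\zeta_{j,i}\) be independent random variables, uniform on \([-1,1]\),
and define the random direction \(\xi\in\R^{\N}\) by
\[
\xi_j=r_j(\zeta_{j,1}+\cdots+\zeta_{j,q_j}).
\]
Then \(|\xi_j|/j^\eta\leq C(\eta)D^{-\eta}\log D\) for all \(j\). Since
\(b\eta>\beta\), for large \(n\) we have
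\begin{equation}\label{eqxi}
2R_n|\xi_j|\leq\sigma j^\eta,\qquad j\geq1 .
\end{equation}
Let \(J=\lfloor\sqrt n\rfloor\), and let \(I\) be uniform on
\(\{0,\ldots,J-1\}\) and independent of \(\xi\).

We will need some freedom to perturb the frequency. Let \(\DC_n(\gamma)\) be
the set of \(\alpha\) for which there is \(\alpha^0\in\DC(\gamma)\) with
\(\sup_j\|\alpha_j-\alpha^0_j\|_{\T}\leq1/n\).

\begin{lemma}\label{lem3}
Let \(n\) be large, \(\alpha\in\DC_n(\gamma)\), \(y\in\Omega\), and
\(t\in[1/2,1]\). The law of \(y+I\alpha+t\xi\) has a density with respect to
Haar measure, and this density lies between \(1/2\) and \(3/2\).
\end{lemma}

\begin{proof}
It suffices to show that the moduli of the Fourier coefficients with
\(k\neq0\) sum to at most \(1/2\). Put \(p(k)=\prod_j(1+j^2k_j^2)\), and note
that \(\sum_j|k_j|\leq p(k)\). By \eqref{eqDC},
\[
\bigl|\mathbb E\,e^{2\pi iIk\cdot\alpha}\bigr|
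\leq\frac1{2J\|k\cdot\alpha^0\|_{\T}}+\frac{2\pi J}n\sum_j|k_j|
\leq\frac{C(\gamma)p(k)}J .
\]
For \(k_j\neq0\),
\[
\bigl|\mathbb E\,e^{2\pi itk_j\xi_j}\bigr|
\leq\min\bigl\{1,(\pi r_j|k_j|)^{-q_j}\bigr\}
\leq\begin{cases}D^{4\eta}k_j^{-4},&j\leq D,\\(jk_j)^{-4},&j>D.\end{cases}
\]
By independence, the sum in question is at most
\[
\frac{C(\gamma)}J\prod_{j\leq D}(1+Cj^2D^{4\eta})\prod_{j>D}(1+Cj^{-2})
\leq\frac{C(\gamma)}J\,(CD^{2+4\eta})^D .
\]
This tends to zero, because \(D\log D=o(\log n)\).
\end{proof}

\subsection{The large deviation theorem}

\begin{proposition}\label{prop1}
Let \(A\) be \(\SL\)-valued with \(\|A\|_{\sigma,\eta}\leq e^M\), where
\(M\geq1\). For large \(n\) and every \(\alpha\in\DC_n(\gamma)\),
\begin{gather}
\max_\Omega u_n\leq L_n+\frac{CM}{R_n},\label{equpper}\\
\bigl|\{\theta:|u_n(\theta)-L_n|>M\delta\}\bigr|\leq Ce^{-c\delta R_n},
\qquad\delta>0.\label{eqLDT}
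\end{gather}
\end{proposition}

\begin{proof}
Let \(a=u_n(\theta^*)\geq0\) be the maximum of \(u_n\) on \(\Omega\). Since
\(\|A^{-1}\|=\|A\|\),
\begin{equation}\label{eqinv}
|u_n(\theta+\alpha)-u_n(\theta)|\leq\frac{2M}n .
\end{equation}
For fixed \(I\) and \(\xi\), consider
\(\varphi(s)=u_n(\theta^*+I\alpha+s\xi)\). By \eqref{eqxi}, it is subharmonic
and at most \(M\) on \(\{|s|<R_n\}\). It is at most \(a\) for real \(s\), and
\(\varphi(0)\geq a-2M/\sqrt n\) by \eqref{eqinv}. Lemma~\ref{lem1} gives
\[
\bigl|\{t\in[1/2,1]:\varphi(t)<a-M\delta\}\bigr|\leq Ce^{-c\delta R_n}.
\]
Averaging over \(I\) and \(\xi\) and using the lower bound in
Lemma~\ref{lem3}, we obtain
\[
|\{u_n<a-M\delta\}|\leq Ce^{-c\delta R_n}.
\]
Integration in \(\delta\) proves \eqref{equpper}. Since \(L_n\leq a\), the last
display also bounds the lower deviations in \eqref{eqLDT}. By \eqref{equpper}
there are no upper deviations unless \(\delta R_n\leq C\), and in that case
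\eqref{eqLDT} is trivial after enlarging the constant.
\end{proof}

\section{Continuity and positivity of the Lyapunov exponent}
\label{sec4}

In this section \(\eta>0\) is arbitrary and \(\beta=\eta/2\). We use the
avalanche principle \cite[Proposition~2.2]{GoldsteinSchlag} in the following
form. If \(B_1,\ldots,B_K\in\SL\) satisfy \(\min_i\|B_i\|\geq\mu>K\) and
\[
\max_{i<K}\bigl(\log\|B_{i+1}\|+\log\|B_i\|-\log\|B_{i+1}B_i\|\bigr)
<\tfrac12\log\mu,
\]
then
\begin{equation}\label{eqAP}
\Bigl|\log\|B_K\cdots B_1\|+\sum_{i=2}^{K-1}\log\|B_i\|
-\sum_{i=1}^{K-1}\log\|B_{i+1}B_i\|\Bigr|\leq\frac{CK}\mu .
\end{equation}

\subsection{A finite-scale criterion}

\begin{proposition}\label{prop2}
For every \(\delta>0\) there is \(n_1=n_1(\delta,\gamma,\sigma,\eta)\) with the
following property. Let \(\alpha\in\DC(\gamma)\), let \(A\) and \(M\) be as in
Proposition~\ref{prop1}, and suppose that for some \(n\geq n_1\),
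\[
L_n\geq100\delta M,\qquad L_n-L_{2n}\leq\delta M .
\]
Then \(|L(\alpha,A)-2L_{2n}+L_n|\leq CM/\log n\).
\end{proposition}

\begin{proof}
We first assume only that
\begin{equation}\label{eqhyp}
L_n\geq50\delta M,\qquad L_n-L_{2n}\leq\delta M .
\end{equation}
Put \(K=\lceil(\log n)^2\rceil\). By \eqref{eqLDT}, outside a set of measure
\(CKe^{-c\delta R_n}\leq1/K\) we have
\[
|u_n(\theta+in\alpha)-L_n|\leq\delta M,\qquad
|u_{2n}(\theta+in\alpha)-L_{2n}|\leq\delta M,\qquad 0\leq i<2K .
\]
For these \(\theta\), the blocks \(B_{i+1}=A^{(n)}(\alpha,\theta+in\alpha)\)
have norm at least \(\mu=e^{49\delta Mn}\), and
\[
\log\|B_{i+1}\|+\log\|B_i\|-\log\|B_{i+1}B_i\|\leq6\delta Mn .
\]
Apply \eqref{eqAP} to \(K\) blocks and to \(2K\) blocks, divide by the total
length, and integrate. On the exceptional set we use \(0\leq u_i\leq M\). The
result is
\begin{equation}\label{eqstep}
|L_{Kn}-\Theta_n|+|L_{2Kn}-\Theta_n|\leq\frac{CM}K,
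\qquad\Theta_n:=2L_{2n}-L_n .
\end{equation}
In particular, \(|\Theta_{Kn}-\Theta_n|\) and \(L_{Kn}-L_{2Kn}\) are at most
\(CM/K\).

Now iterate the map \(n\mapsto Kn\). The scale at least doubles at each step,
so the errors sum to at most
\[
CM\sum_{i\geq0}(\log n+i\log2)^{-2}\leq\frac{CM}{\log n}.
\]
Initially \(\Theta_n\geq98\delta M\). Hence, if \(n_1\) is large,
\eqref{eqstep} reproduces \eqref{eqhyp} at every step. The values of
\(\Theta\) along the iteration converge to \(L(\alpha,A)\), which proves the
claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

\begin{proof}[Proof of part (1)]
Each \(L_n\) is continuous in \((\alpha,A)\). By \eqref{eqLE}, \(L\) is upper
semicontinuous and nonnegative, so it is continuous at its zeros.

Suppose that \(L(\alpha,A)>0\). Choose \(M\geq1\) with
\(\|A\|_{\sigma,\eta}<e^M\), and put \(\delta=L(\alpha,A)/(200M)\). For every
large \(n\), the hypotheses of Proposition~\ref{prop2} hold with strict
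inequalities at \((\alpha,A)\), and hence on a neighborhood of that point. On
this neighborhood, \(L\) is within \(CM/\log n\) of the continuous function
\(2L_{2n}-L_n\). Since \(n\) is arbitrarily large, \(L\) is continuous at
\((\alpha,A)\).
\end{proof}

\begin{proof}[Proof of part (2)]
We first show that the distribution of \(v\) has no atoms. By analyticity, the
set \(Z=\{v=E\}\) meets each circle parallel to a coordinate axis in a finite
set or in the whole circle. Thus the Fourier coefficients of \(\mathbf1_Z\)
vanish for \(k\neq0\), and \(|Z|\in\{0,1\}\). Since \(Z\) is closed and \(v\) is
nonconstant, \(|Z|=0\). It follows that
\begin{equation}\label{eqatoms}
\sup_{E\in\R}|\{|v-E|\leq\kappa\}|\longrightarrow0\qquad(\kappa\to0).
\end{equation}

Recall that a product of \(n\) Schr\"odinger matrices whose upper left entries
have modulus at least \(B\geq2\) has norm at least \((B-1)^n\). Put
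\(V=\|v\|_{\sigma,\eta}\). For \(|E|\geq2\lambda V\) and large \(\lambda\), this
gives \(L_{\lambda v}(\alpha,E)\geq\log(\lambda V-1)\).

For \(|E|\leq2\lambda V\), take \(M=\log(3\lambda V+1)\) and
\(\delta=\varepsilon/200\). Fix \(n\geq n_1(\delta,\gamma,\sigma,\eta)\) so large
that the error in Proposition~\ref{prop2} is at most \(\delta M\). By
\eqref{eqatoms}, the set of \(\theta\) such that
\[
|E-\lambda v(\theta+i\alpha)|\geq\lambda^{1-\delta/2},\qquad0\leq i<2n,
\]
has measure tending to \(1\) as \(\lambda\to\infty\), uniformly in \(\alpha\) and
\(E\). Since \(M/\log\lambda\to1\), for large \(\lambda\) we obtain
\((1-\delta)M\leq L_{2n}\leq L_n\leq M\). Proposition~\ref{prop2} now gives
\[
L_{\lambda v}(\alpha,E)\geq(1-3\delta)M\geq(1-\varepsilon)\log\lambda .
\qedhere
\]
\end{proof}

\section{Eigenvalue counting and determinant bounds}
\label{sec5}

For the rest of the paper, \(\eta>1\), and the real function
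\(v\in\cA_{\sigma,\eta}\) and the phase \(\theta\) are fixed. Set
\[
V=\|v\|_{\sigma,\eta},\qquad E_*=V+2,\qquad M=\log(2E_*+1).
\]
We use the truncations
\(v_n(y)=\sum_{|k|_\eta\leq n^2}\widehat v(k)e^{2\pi ik\cdot y}\). Each \(v_n\) is
a real trigonometric polynomial in the first \(n^2\) coordinates, of degree at
most \(n^2\) in each of them, and
\begin{equation}\label{eqtrunc}
\|v_n\|_{\sigma,\eta}\leq V,\qquad
\max_\Omega|v-v_n|\leq Ve^{-2\pi\sigma n^2}.
\end{equation}

For an integer interval \(\Lambda\), let \(H_\Lambda\) be the restriction of
\(H_{\alpha,v,\theta}\) to \(\Lambda\), and put
\(P_\Lambda(E)=\det(E-H_\Lambda)\). The eigenvalues of such restrictions are
simple and lie in \([-E_*,E_*]\). We write \(\Lambda_N=[-N,N]\).

\subsection{Decoupling the phase from the frequency}

\begin{lemma}\label{lem4}
Let \(F(y,\alpha)\) be a bounded Borel function on \(\T^d\times\T^d\). Suppose
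that its total variation in each coordinate \(\alpha_j\), with all other
variables fixed, is at most \(B\). Then, for every \(y^0\in\T^d\) and every
integer \(q\neq0\),
\[
\Bigl|\int F(y^0+q\alpha,\alpha)\,d\alpha-\iint F(y,\alpha)\,dy\,d\alpha\Bigr|
\leq\frac{dB}{|q|}.
\]
\end{lemma}

\begin{proof}
For \(d=1\), the first integral is the integral over \(y\) of the average of
\(F(y,\cdot)\) over the \(|q|\) equally spaced solutions of \(y^0+q\alpha=y\).
This Riemann sum differs from \(\int F(y,\alpha)\,d\alpha\) by at most
\(B/|q|\). For general \(d\), replace the coordinates \(y^0_j+q\alpha_j\) by
independent variables \(y_j\) one at a time, using the case \(d=1\) at each
step.
\end{proof}

\subsection{A determinant bound at all energies}

\begin{proposition}\label{prop3}
For every large \(N\), there is a set of frequencies of measure at most
\(N^{-1/50}\) such that the following holds for every rationally independent
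\(\alpha\) outside this set. If \(|E|\leq E_*\) and
\(\dist(E,\spec H_{\Lambda_N})\geq\exp(-N^{1/120})\), then
\begin{equation}\label{eqdet}
\frac1{2N+1}\log|P_{\Lambda_N}(E)|\geq L_v(\alpha,E)-N^{-1/120}.
\end{equation}
\end{proposition}

\begin{proof}
Set \(n=\lfloor N^{1/50}\rfloor\), \(d=n^2\), and \(p=n^{16}\). In the first
three steps the potential is \(v_n\), so only \(d\) coordinates of the phase and
the frequency matter. Let \(e_1(y,\alpha)<\cdots<e_n(y,\alpha)\) be the
eigenvalues of the restriction of \(H_{\alpha,v_n,y}\) to \([0,n-1]\). Define
\[
\nu(y,\alpha,E)=\frac1n\#\{i:e_i(y,\alpha)\leq E\},\qquad
\overline\nu_\alpha(E)=\int\nu(y,\alpha,E)\,dy,\qquad
g=\nu-\overline\nu_\alpha .
\]
Since the eigenvalues are simple, the jumps of the distribution function
\(\overline\nu_\alpha\) are at most \(1/n\).

\smallskip
\noindent\emph{Step 1: Variation in the frequency.}
We claim that, for all \(y,y',i,k\) and every integer \(x\geq0\), the indicator
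of the inequality
\begin{equation}\label{eqorder}
e_i(y+x\alpha,\alpha)\leq e_k(y',\alpha)
\end{equation}
has total variation at most \(Cn^6(x+n)^2\) in each coordinate \(\alpha_j\).

Both sides are real analytic functions of \(\alpha_j\in\T\), and we may assume
that they are not identical. Put \(z=e^{2\pi i\alpha_j}\). After multiplication
by a power of \(z\), each of the two characteristic polynomials is a nonzero
polynomial in \((z,E)\) of degree at most \(3n^3(x+n)\). Let \(\mathcal C\) be
the reduced plane curve defined by their product. Where equality holds in
\eqref{eqorder}, two distinct local branches of \(\mathcal C\) meet, so
\(\mathcal C\) has a singular point. A reduced plane curve of degree \(D\) has
at most \(D(D-1)/2\) singular points. This proves the claim.

\smallskip
\noindent\emph{Step 2: A mean square estimate.}
Set
\begin{align*}
\Gamma(y,y',\alpha)&=\int g(y,\alpha,E)\,g(y',\alpha,E)\,d\overline\nu_\alpha(E),\\
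W(y,\alpha)&=\int\Bigl(\frac1p\sum_{x=0}^{p-1}g(y+x\alpha,\alpha,E)\Bigr)^2
d\overline\nu_\alpha(E)
=\frac1{p^2}\sum_{x,x'=0}^{p-1}\Gamma(y+x\alpha,y+x'\alpha,\alpha).
\end{align*}
Integration against \(d\overline\nu_\alpha\) amounts to evaluating at
\(E=e_k(y'',\alpha)\) and averaging over \(k\) and \(y''\). Thus \(\Gamma\) and
\(W\) are averages of products of two differences of indicators of the form
\eqref{eqorder}. By Step~1, their variations in each \(\alpha_j\) are at most
\(Cn^8\) and \(Cn^6p^2=Cn^{38}\), respectively.

Since \(\int\Gamma(y,y',\alpha)\,dy'=0\), Lemma~\ref{lem4} gives
\[
\Bigl|\int\Gamma(y,y+q\alpha,\alpha)\,d\alpha\Bigr|\leq\frac{Cn^{10}}{|q|},
\qquad q\neq0 .
\]
Also \(|\Gamma|\leq1\), so summation over \(q=x'-x\) yields
\[
\iint W(y,\alpha)\,dy\,d\alpha\leq\frac{Cn^{10}\log p}p\leq Cn^{-5}.
\]
A second application of Lemma~\ref{lem4}, now to \(W\), gives
\begin{equation}\label{eqW}
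\frac1{2N+1}\sum_{x\in\Lambda_N}\int W(\theta+x\alpha,\alpha)\,d\alpha
\leq Cn^{-5}+\frac{Cn^{40}\log N}N\leq Cn^{-5}.
\end{equation}

Let
\[
S_\alpha(E)=\frac1{2N+1}\sum_{x\in\Lambda_N}g(\theta+x\alpha,\alpha,E).
\]
Replacing each term by the average of \(p\) consecutive terms changes
\(S_\alpha\) by at most \(Cp/N\). The Cauchy--Schwarz inequality and \eqref{eqW}
therefore imply
\(\iint S_\alpha^2\,d\overline\nu_\alpha\,d\alpha\leq Cn^{-5}\). Consequently,
outside a set of frequencies of measure \(Cn^{-2}\leq N^{-1/50}\),
\begin{equation}\label{eqS}
\int S_\alpha(E)^2\,d\overline\nu_\alpha(E)\leq n^{-3}.
\end{equation}

\smallskip
\noindent\emph{Step 3: A uniform estimate.}
Fix a rationally independent \(\alpha\) satisfying \eqref{eqS}. The function
\(\overline\nu_\alpha+S_\alpha\) is nondecreasing with values in \([0,1]\). If
\(S_\alpha(E_0)\geq4/n\), then \(S_\alpha\geq2/n\) on
\[
\{E>E_0:\overline\nu_\alpha(E)\leq\overline\nu_\alpha(E_0)+2/n\}.
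\]
This set has \(d\overline\nu_\alpha\)-measure at least \(1/n\), which
contradicts \eqref{eqS}. The case \(S_\alpha(E_0)\leq-4/n\) is excluded in the
same way, using energies \(E\leq E_0\). Hence \(\sup|S_\alpha|\leq4/n\).

Let \(\nu_N\) be the normalized eigenvalue counting function of the box
\(\Lambda_N\), and let \(\mathcal N\) be the integrated density of states, both
for the potential \(v_n\). Removing one bond changes an unnormalized counting
function by at most \(2\). We cut \(\Lambda_N\) into blocks of length \(n\) and
average over the \(n\) positions of the cuts. This gives
\[
\sup_E|\nu_N-\overline\nu_\alpha-S_\alpha|\leq\frac Cn+\frac{Cn}N .
\]
The same estimate, averaged over the phase and taken for boxes of length
tending to infinity, gives \(\sup|\mathcal N-\overline\nu_\alpha|\leq C/n\).
Therefore
\begin{equation}\label{eqdisc}
\sup_E|\nu_N(E)-\mathcal N(E)|\leq C/n .
\end{equation}

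\smallskip
\noindent\emph{Step 4: The determinant.}
Put \(\omega=e^{-\sqrt n}\) and \(f(E')=\log|E+i\omega-E'|\). On
\([-E_*,E_*]\), this function has total variation at most \(C\sqrt n\) and
Lipschitz constant at most \(1/\omega\). By \eqref{eqdisc},
\[
\Bigl|\int f\,d\nu_N-\int f\,d\mathcal N\Bigr|\leq C/\sqrt n .
\]
By \eqref{eqtrunc} and Weyl's inequality, replacing \(v_n\) by \(v\) changes
each integral by at most \(Ve^{-2\pi\sigma n^2}/\omega\). Let \(\mathcal N_v\)
be the integrated density of states of \(v\). The Thouless formula
\cite{DamanikFillman} states that
\(L_v(\alpha,E)=\int\log|E-E'|\,d\mathcal N_v(E')\), and this is at most
\(\int f\,d\mathcal N_v\). Thus
\[
\frac1{2N+1}\log|P_{\Lambda_N}(E+i\omega)|\geq L_v(\alpha,E)-\frac C{\sqrt n}.
\]
Finally, \(\dist(E,\spec H_{\Lambda_N})\geq\sqrt\omega\) for large \(N\), so
replacing \(E+i\omega\) by \(E\) lowers the left side by at most \(\omega\).
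This proves \eqref{eqdet}.
\end{proof}

\section{Elimination of resonant frequencies}
\label{sec6}

Fix \(\gamma>0\) and \(1<\beta<\eta\). For large \(N\), set
\[
\ell=\lfloor N^{1/200}\rfloor,\qquad d=N^2,\qquad R=(\log\ell)^\beta,\qquad
\delta_N=(\log N)^{(1-\beta)/2}.
\]
Then \(\delta_N\to0\), while \(\delta_NR\geq c(\log N)^{(1+\beta)/2}\).

Throughout this section the potential is \(v_N\), so only the first \(d\)
coordinates of the phase and the frequency enter the operator. We identify
\(z\in\C^d\) with \((z,0,0,\ldots)\). Let
\(E_1(\alpha)<\cdots<E_{2N+1}(\alpha)\) be the eigenvalues of the restriction of
\(H_{\alpha,v_N,\theta}\) to \(\Lambda_N\), and define
\[
w_k(y,\alpha)=\frac1\ell\log\bigl\|A^{(\ell)}_{v_N,E_k(\alpha)}(\alpha,y)\bigr\|,
\qquad\overline w_k(\alpha)=\int w_k(y,\alpha)\,dy .
\]
We have \(\|A_{v_N,E}\|_{\sigma,\eta}\leq e^M\) for all complex
\(|E|\leq E_*\). In particular, \(0\leq w_k\leq M\).

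\subsection{Regular frequencies}

\begin{lemma}\label{lem5}
For large \(N\), there is a Borel set \(G\subset\Omega\) with
\(|\Omega\setminus G|\leq2/N\) such that the following holds for
\(\alpha\in G\).
\begin{enumerate}
\item Each \(E_k\) extends holomorphically to the polydisc
\(\cD(\alpha,N^{-18})\) in the first \(d\) coordinates, and \(|E_k|\leq E_*\)
there.
\item There is a set \(Y(\alpha)\subset\T^d\) of measure at most \(1/N\) such
that
\[
|w_k(y,\alpha+z)-w_k(y,\alpha)|\leq1/\ell
\]
for all \(k\), all \(y\notin Y(\alpha)\), and all \(z\in\R^d\) with
\(\|z\|_\infty<N^{-18}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(r=\sigma/N\). If \(|\im\alpha_j|<r\), then \(y+x\alpha\in\Omega_\sigma\) for
all real \(y\) and \(|x|\leq N\). On this domain the box operator is
holomorphic in \(\alpha\), and its eigenvalues have modulus at most \(E_*\).

Let \(f(y,\alpha,E)\) be the sum of the squares of the entries of
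\(B=A^{(\ell)}_{v_N,E}(\alpha,y)\). It is holomorphic in \(\alpha\) and
polynomial in \(E\), and \(|f|\leq2e^{2M\ell}\) for \(|E|\leq E_*\). For real
arguments,
\begin{equation}\label{eqHS}
1\leq\|B\|^2\leq f\leq2\|B\|^2 .
\end{equation}
The functions
\[
\Delta(\alpha)=\prod_{i<k}\bigl(E_i(\alpha)-E_k(\alpha)\bigr)^2,\qquad
F_y(\alpha)=\prod_kf\bigl(y,\alpha,E_k(\alpha)\bigr)
\]
are symmetric in the eigenvalues. Hence they are holomorphic for
\(|\im\alpha_j|<r\), and their moduli are at most \(e^{CN^2}\).

For real \(\alpha\), we have \(F_y\geq1\) and \(\Delta\geq e^{-CN^3}\). To see
the second bound, let \(\phi_E\) solve the eigenvalue equation with
\(\phi_E(-N-1)=0\) and \(\phi_E(-N)=1\). Then
\(\|\phi_E-\phi_{E'}\|_{\ell^2(\Lambda_N)}\leq e^{CN}|E-E'|\) for
\(E,E'\in[-E_*,E_*]\). At two distinct eigenvalues these vectors are orthogonal
and have norm at least \(1\), so the eigenvalues are at least \(e^{-CN}\) apart.

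Apply Lemma~\ref{lem2} with \(Q=CN^3\) and \(\kappa=N^{-16}\). For \(\Delta\),
and for each \(F_y\), the set of \(\alpha\) for which there is a zero in
\(\cD(\alpha,\kappa/4)\) has measure at most \(CN^{-5/2}\leq N^{-2}\). Let
\(Y(\alpha)\) be the set of \(y\) for which \(F_y\) has a zero in this polydisc.
Let \(G\) be the set of \(\alpha\) for which \(\Delta\) has no zero there and
\(|Y(\alpha)|\leq1/N\). By Fubini's theorem and Markov's inequality,
\(|\Omega\setminus G|\leq2/N\).

For \(\alpha\in G\), the eigenvalues are simple throughout
\(\cD(\alpha,\kappa/4)\). They therefore form holomorphic branches, which keep
their order at real points. This proves (1). If \(y\notin Y(\alpha)\), then
\[
h(z)=\log\bigl|f\bigl(y,\alpha+z,E_k(\alpha+z)\bigr)\bigr|
\]
is pluriharmonic for \(\|z\|_\infty<\kappa/4\), with \(h\leq2M\ell+1\) and
\(h(0)\geq0\). Harnack's inequality on complex lines gives
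\(|h(z)-h(0)|\leq C\ell N^{-2}\leq1\) for \(\|z\|_\infty<N^{-18}\). Together
with \eqref{eqHS}, this proves (2).
\end{proof}

Let \(\alpha\in G\cap\DC(\gamma)\), and let \(z\in\R^d\) satisfy
\(\|z\|_\infty<N^{-18}\). Integrating part (2) gives
\begin{equation}\label{eqmean}
|\overline w_k(\alpha+z)-\overline w_k(\alpha)|\leq2M/\ell .
\end{equation}
Since \(\alpha+z\in\DC_\ell(\gamma)\), the bound \eqref{equpper} then yields
\begin{equation}\label{eqmax}
\max_yw_k(y,\alpha+z)\leq\overline w_k(\alpha)+C_0/R
\end{equation}
for a constant \(C_0\).

\subsection{Large deviations along the eigenvalue branches}

\begin{proposition}\label{prop4}
For large \(N\), all \(\alpha\in\DC(\gamma)\) outside a set of measure at most
\(3/N\) satisfy
\begin{equation}\label{eqgood}
w_k(\theta+m\alpha,\alpha)\geq\overline w_k(\alpha)-\delta_N,
\qquad1\leq k\leq2N+1,\quad N^{20}\leq|m|\leq N^{22}.
\end{equation}
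\end{proposition}

\begin{proof}
Fix \(k\) and \(m\), and let \(B\) be the set of \(\alpha\in G\cap\DC(\gamma)\)
for which the inequality fails. We will show that
\begin{equation}\label{eqB}
|B|\leq Ce^{-c\delta_NR}.
\end{equation}
Since \(\beta>1\), the right side decays faster than every power of \(N\). A
union over \(k\) and \(m\), together with Lemma~\ref{lem5}, then proves the
proposition.

Let \((I,\xi)\) be the random data of Section~\ref{sec3} at scale \(\ell\), and
let \(\xi'\in\R^d\) consist of the first \(d\) coordinates of \(\xi\). Let \(t\)
be uniform on \([1/2,1]\) and \(\alpha\) uniform on \(\Omega\), with all these
variables independent. Set
\[
m'=m+I,\qquad\alpha'=\alpha+\frac{t\xi'}{m'},\qquad
y'=\theta+m'\alpha'=\theta+m\alpha+I\alpha+t\xi' .
\]
Since \(\|\xi'\|_\infty\leq C\log N\) and \(|m'|\geq N^{20}/2\),
\begin{equation}\label{eqshort}
2R\,\|\xi'/m'\|_\infty<N^{-18}.
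\end{equation}
For a constant \(C_1\) to be chosen, we estimate from both sides the
probability of the event
\[
\mathcal E=\bigl\{\alpha\in B\ \text{ and }\
w_k(y',\alpha')\geq\overline w_k(\alpha)-C_1/R\bigr\}.
\]

\smallskip
\noindent\emph{Step 1: The lower bound.}
Condition on \(\alpha\in B\) and on \(t\). By Lemma~\ref{lem3}, the first \(d\)
coordinates of \(y'\) have a density at most \(3/2\). By \eqref{eqLDT}, we can
choose \(C_1\) so that
\[
\bigl|\{y:w_k(y,\alpha)<\overline w_k(\alpha)-(C_1-1)/R\}\bigr|\leq\frac1{10}.
\]
With conditional probability at least \(1/2\), the point \(y'\) avoids both
this set and \(Y(\alpha)\). In that case \eqref{eqshort} and
Lemma~\ref{lem5}(2) show that \(\mathcal E\) occurs, since \(1/\ell\leq1/R\).
Hence
\begin{equation}\label{eqlow}
\mathbb P(\mathcal E)\geq|B|/2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: The upper bound.}
By translation invariance, \(\alpha'\) is uniform on \(\Omega\) and independent
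of \((I,\xi,t)\). Condition on \((\alpha',I,\xi)\). Then \(y'\) is fixed, \(t\)
is still uniform, and \(\alpha=\alpha^t\), where
\[
\alpha^s:=\alpha'-\frac{s\xi'}{m'},\qquad s\in\C .
\]
Let \(T\) be the set of \(t\in[1/2,1]\) for which \(\mathcal E\) occurs.

Suppose that \(T\) contains a point \(t_0\). Then
\(\alpha^{t_0}\in G\cap\DC(\gamma)\). By \eqref{eqshort}, \(\alpha^s\) lies in
\(\cD(\alpha^{t_0},N^{-18})\) for \(|s|<R\), so \(E_k(\alpha^s)\) is holomorphic
in \(s\). Define
\[
\varphi(s)=\frac1\ell\log
\bigl\|A^{(\ell)}_{v_N,E_k(\alpha^s)}(\alpha^s,\theta+m'\alpha^s)\bigr\|,
\qquad|s|<R .
\]
The potential is sampled at the points \(\theta+(m'+x)\alpha^s\) with
\(0\leq x<\ell\). The imaginary part of their \(j\)-th coordinate has modulus at
most \(2R|\xi_j|\), so they lie in \(\Omega_\sigma\) by \eqref{eqxi}. Thus
\(\varphi\) is subharmonic and \(\varphi\leq M\).

Put \(a=\overline w_k(\alpha^{t_0})+C_0/R\). By \eqref{eqmax}, \(\varphi\leq a\)
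on \((-R,R)\). Since \(t_0\in T\),
\[
\varphi(0)=w_k(y',\alpha')\geq a-(C_0+C_1)/R .
\]
On the other hand, every \(t\in T\) satisfies \(\alpha^t\in B\). Using
\eqref{eqinv}, \(I\leq\sqrt\ell\), and \eqref{eqmean}, we obtain
\[
\varphi(t)\leq w_k(\theta+m\alpha^t,\alpha^t)+\frac{2M}{\sqrt\ell}
<\overline w_k(\alpha^t)-\delta_N+\frac{2M}{\sqrt\ell}
\leq a-\frac{\delta_N}2 .
\]
Lemma~\ref{lem1} gives \(|T|\leq Ce^{-c\delta_NR}\). This bound also holds when
\(T\) is empty, so \(\mathbb P(\mathcal E)\leq Ce^{-c\delta_NR}\). Combined with
\eqref{eqlow}, it proves \eqref{eqB}.
\end{proof}

\section{Decay of generalized eigenfunctions and proof of Theorem~\ref{thm1}}
\label{sec7}

The exceptional measures in Propositions~\ref{prop3} and~\ref{prop4} are
summable over \(N=2,4,8,\ldots\). By the Borel--Cantelli lemma, almost every
\(\alpha\in\DC(\gamma)\) satisfies the conclusions of both propositions for all
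large dyadic \(N\). Fix such an \(\alpha\).

Let \(\psi\neq0\) be a polynomially bounded solution of
\(H_{\alpha,v,\theta}\psi=E\psi\), and suppose that \(L:=L_v(\alpha,E)>0\). Then
\(E\) belongs to the spectrum, so \(|E|\leq E_*\). Fix \(0<\varepsilon<L/4\). By
\eqref{eqLE} and \eqref{equpper}, there is a constant \(C_\varepsilon\), which
may depend on \(\alpha\) and \(E\), such that
\begin{equation}\label{equnif}
\|A^{(n)}_{v,E}(\alpha,y)\|\leq C_\varepsilon e^{(L+\varepsilon)n},
\qquad y\in\Omega,\quad n\geq0 .
\end{equation}
We use two standard formulas \cite{BourgainBook}. The first is
\begin{equation}\label{eqentries}
A^{(n)}_{v,E}(\alpha,\theta+m\alpha)=
\begin{pmatrix}
P_{[m,m+n-1]}&-P_{[m+1,m+n-1]}\\
P_{[m,m+n-2]}&-P_{[m+1,m+n-2]}
\end{pmatrix},
\end{equation}
where the determinants are evaluated at \(E\). In particular,
\(|P_\Lambda|\leq C_\varepsilon e^{(L+\varepsilon)|\Lambda|}\) for every interval
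\(\Lambda\). The second follows from Cramer's rule: if \(x\in[a,b]\) and
\(P_{[a,b]}\neq0\), then
\begin{equation}\label{eqPoisson}
|\psi(x)|\leq
\frac{|P_{[x+1,b]}|\,|\psi(a-1)|+|P_{[a,x-1]}|\,|\psi(b+1)|}{|P_{[a,b]}|}.
\end{equation}

\subsection{Hyperbolicity of distant boxes}

\begin{lemma}\label{lem6}
For all large dyadic \(N\), with \(\ell=\lfloor N^{1/200}\rfloor\),
\[
\|A^{(\ell)}_{v,E}(\alpha,\theta+m\alpha)\|\geq e^{(L-\varepsilon)\ell},
\qquad N^{20}\leq|m|\leq N^{22}.
\]
\end{lemma}

\begin{proof}
Suppose that \(\dist(E,\spec H_{\Lambda_N})\geq\exp(-N^{1/120})\) for
infinitely many dyadic \(N\). For these \(N\), once they are large,
\eqref{eqdet} and \eqref{eqPoisson} give
\[
|\psi(0)|+|\psi(1)|\leq CC_\varepsilon
e^{(L+\varepsilon)(N+1)-(L-\varepsilon)(2N+1)}
\bigl(|\psi(-N-1)|+|\psi(N+1)|\bigr).
\]
The right side tends to zero, which forces \(\psi=0\). Hence, by
\eqref{eqtrunc}, for every large dyadic \(N\) there is an index \(k\) with
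\[
|E-E_k(\alpha)|\leq2\exp(-N^{1/120}).
\]
Consequently, uniformly in \(y\in\Omega\),
\[
\bigl\|A^{(\ell)}_{v,E}(\alpha,y)-A^{(\ell)}_{v_N,E_k(\alpha)}(\alpha,y)\bigr\|
\leq3\ell e^{M\ell}\exp(-N^{1/120})\longrightarrow0 .
\]
Both matrices have norm at least \(1\). Thus \(w_k(\cdot,\alpha)\) is uniformly
within \(o(1)\) of the function \(u_\ell\) associated with \(A_{v,E}\). By
\eqref{eqgood} and \eqref{eqLE},
\[
u_\ell(\theta+m\alpha)\geq L_\ell-\delta_N-o(1)\geq L-\varepsilon .
\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let \(N\) be large and dyadic, let \(2N^{20}\leq|x|\leq N^{22}/2\), and put
\(m=x-\lfloor\ell/2\rfloor\). By Lemma~\ref{lem6}, one of the four determinants
in \eqref{eqentries}, with \(n=\ell\), has modulus at least
\(\frac12e^{(L-\varepsilon)\ell}\). Applying \eqref{eqPoisson} on the
corresponding interval, we obtain
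\begin{equation}\label{eqiter}
|\psi(x)|\leq e^{-(L-4\varepsilon)\ell/2}
\max_{|x'-x|\leq\ell/2+1}|\psi(x')| .
\end{equation}

Given \(x\) with \(|x|\) large, choose the dyadic \(N\) for which
\(N^{21}\leq|x|<(2N)^{21}\). We may iterate \eqref{eqiter}
\[
\Bigl\lfloor\frac{|x|-2N^{20}}{\ell/2+1}\Bigr\rfloor=(1-o(1))\frac{2|x|}\ell
\]
times, since all the points reached have modulus between \(2N^{20}\) and
\(2|x|\leq N^{22}/2\). As \(\psi\) is polynomially bounded, this gives
\[
\limsup_{|x|\to\infty}\frac{\log|\psi(x)|}{|x|}\leq-(L-4\varepsilon).
\]
Conversely, a matrix in \(\SL\) has the same norm as its inverse, so
\eqref{equnif} implies
\[
|\psi(x)|^2+|\psi(x+1)|^2\geq c(\psi,\varepsilon)e^{-2(L+\varepsilon)|x|}.
\]
Letting \(\varepsilon\to0\) proves \eqref{eqdecay}. Taking the union over
\(\gamma=1/2,1/3,\ldots\) covers almost every \(\alpha\in\Omega\).

By the Shnol--Berezanskii theorem \cite{DamanikFillman}, every spectral
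measure of \(H_{\alpha,v,\theta}\) is carried by the energies that admit a
nonzero polynomially bounded solution. We have shown that each such energy
with positive Lyapunov exponent is an eigenvalue. There are only countably
many eigenvalues, so the spectral measures are pure point on
\(\{E:L_v(\alpha,E)>0\}\).

Finally, the exceptional sets of Propositions~\ref{prop3} and~\ref{prop4} are
given by the failure of \eqref{eqS} and \eqref{eqgood}, which are Borel
conditions on \((\alpha,\theta)\). The statement for almost every pair
therefore follows from Fubini's theorem.
\end{proof}

\end{document}
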